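\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\A}{\mathbb A}
\newcommand{\bQl}{\overline{\mathbb Q}_\ell}
\newcommand{\bFl}{\overline{\mathbb F}_\ell}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pab}{\pi_1^{\mathrm{ab}}}
\newcommand{\RHom}{R\mathcal Hom}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}

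\newtheorem{definition}[subsection]{Definition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}
\title[Twist formula on arithmetic schemes]{Artin class and the twist formula for $\varepsilon$-factors on arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the twist formula of Umezaki, Yang and Zhao from smooth projective varieties over a finite field to all proper schemes over the ring of integers of a local field, including the case of mixed characteristic. The zero-cycles in the formula are built from nearby cycles.

For the constant sheaf on a regular scheme, we prove that the twist is computed by Bloch's localized Chern class, up to a root of unity of $p$-power order, where $p$ is the residue characteristic. No condition is imposed on the closed fiber or on the wild ramification.
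\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $K$ be a non-archimedean local field with ring of integers $\cO_K$ and residue field $k$ of characteristic $p$. Put $S=\Spec\cO_K$, with closed point $s$ and generic point $\eta$. Let $\Lambda$ be $\bFl$ or $\bQl$, where $\ell\neq p$. Fix a non-trivial additive character $\psi\colon K\to\Lambda^\times$, and let $n(\psi)$ be the largest $n$ such that $\psi$ kills $\mathfrak m_K^{-n}$. For a proper $S$-scheme $X$ and $\F\in D^b_c(X,\Lambda)$, put
\begin{equation}\label{eq:eps}
\varepsilon(X,\F,\psi)=\varepsilon_0\bigl(R\Gamma(X_{\bar\eta},\F),\psi\bigr)\cdot\det\bigl(-\Frob_k;R\Gamma(X_{\bar s},\F)\bigr)^{-1},
\end{equation}
where $\varepsilon_0$ is Deligne's local constant. For a proper scheme over the integers of a number field, these are the contributions of the finite places to the constant of the conjectural functional equation.

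\subsection{}
We study how \eqref{eq:eps} changes when $\F$ is tensored with a smooth sheaf $\G$ of rank $r$ on $X$. The reciprocity map $CH_0(X_s)\to\pab(X_s)=\pab(X)$ allows us to evaluate $\det\G$ on zero-cycles of the closed fiber. For $X=S$, the answer is Deligne's formula for unramified twists. If $X$ is a smooth projective variety over $k$, then $\psi$ plays no role, and Umezaki, Yang and Zhao \cite[Theorem 1.5]{UYZ} proved that
\begin{equation}\label{eq:UYZ}
\varepsilon(X,\F\otimes\G)=\varepsilon(X,\F)^r\cdot\det\G(-cc_X\F),
\end{equation}
where $cc_X\F$ is T.~Saito's characteristic class. This is a variant of a conjecture of Kato and T.~Saito \cite[Conjecture 4.3.11]{KS08}.

For general $X$, we decompose the nearby cycles of $\F$ under the inertia group and take the characteristic classes of the multiplicity sheaves. This yields two classes $a_X\F$ and $b_X\F$ (Definition \ref{def:artin}). We call $a_X\F$ the \emph{Artin class}.

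\begin{theorem}[see Theorem \ref{thm:twist}]\label{mainA}
For every proper $S$-scheme $X$, we have
\begin{equation}\label{eq:mainA}
\frac{\varepsilon(X,\F\otimes\G,\psi)}{\varepsilon(X,\F,\psi)^r}=\det\G\bigl(a_X\F+n(\psi)\cdot b_X\F\bigr).
\end{equation}
\end{theorem}

If $X_\eta$ is empty, then $a_X\F=-cc_X\F$ and $b_X\F=0$. Thus \eqref{eq:mainA} contains \eqref{eq:UYZ}.

\subsection{}\label{sub:model}
For $\F=\Lambda$, formula \eqref{eq:UYZ} is a theorem of S.~Saito \cite{SS84}, and the class in it is the top Chern class of the tangent bundle. Our main result is the arithmetic counterpart of this description. By a \emph{regular model} we mean a regular connected scheme $X$, proper and flat over $S$, with smooth generic fiber. If $n$ is its relative dimension, Bloch \cite{Bloch} defined the class
\[
(\Delta_X,\Delta_X)_S=(-1)^{n+1}c^{X}_{n+1,X_s}(\Omega^1_{X/S})\cap[X]\in CH_0(X_s).
\]

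\begin{theorem}[see Theorem \ref{thm:bloch}]\label{mainB}
Let $X$ be a regular model. Then $a_X\bQl+(\Delta_X,\Delta_X)_S$ is killed by a power of $p$ in $\pab(X)$. Hence, if $\Lambda=\bQl$ and $n(\psi)=0$, we have
\begin{equation}\label{eq:mainB}
\frac{\varepsilon(X,\G,\psi)}{\varepsilon(X,\bQl,\psi)^r}=\zeta\cdot\det\G\bigl(-(\Delta_X,\Delta_X)_S\bigr),
\end{equation}
where $\zeta$ is an element of $p$-power order in the image of $\det\G$. If $X\to S$ is smooth outside finitely many points, then $\zeta=1$.
\end{theorem}

In particular $\zeta=1$ whenever the image of $\det\G$ has no element of order $p$. We expect that $\zeta=1$ always, but we do not prove this. Our method treats a character of order $\ell^m$ by means of sheaves of $\mathbb Z/\ell^m$-modules on $X$, and this requires $\ell\ne p$. Theorem \ref{mainA} has no such ambiguity.

\subsection{}
The closest earlier work is the following. Guignard \cite[Theorem 1.6]{Gu} proved a twist formula for all proper schemes over a perfect field of characteristic $p$, with a zero-cycle that depends on choices. He also obtained locality results over traits of equal characteristic, by applying linearized Artin conductors to vanishing cycles. Our definition of $a_X\F$ follows that idea, and Theorem \ref{mainA} is deduced from his twist formula and from \eqref{eq:UYZ}. Over fields, there are also a relative form of \eqref{eq:UYZ} \cite{YZ21} and a refinement modulo roots of unity \cite{Ta}. In mixed characteristic, T.~Saito \cite{Sa93} computed $\varepsilon$-factors of tame sheaves on models with tame normal crossing reduction, and \cite{CPT} works under hypotheses of the same kind.

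Theorem \ref{mainB} needs no such hypothesis. On taking degrees it gives Bloch's conductor formula, which is proved for curves in \cite{Bloch}, for normal crossing fibers in \cite{KS04}, in equal characteristic in \cite{Sa21}, and for hypersurfaces in \cite{BP}. The degree accounts only for those twists that come from $S$. The other twists depend on the torsion in $\pab(X)$, which cannot be seen with rational coefficients. We use none of these conductor formulas, except that the last assertion of Theorem \ref{mainB} is derived from the Deligne--Milnor formula of \cite{BP}.

\subsection{}
Let $X$ be a regular connected scheme, proper and flat over $\mathbb Z$, and let $\G$ be a complex representation of $\pi_1(X)$ of dimension $r$ with finite image. For each prime $p$, define $\varepsilon_p(X,\G)\in\mathbb C^\times$ by \eqref{eq:eps}, using $X_{\mathbb Z_p}$, a character with $n(\psi)=0$, and an isomorphism $\bQl\simeq\mathbb C$ for some $\ell\neq p$. Let $c_X$ be the sum of the Bloch classes of the fibers.

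\begin{corollary}[see Subsection \ref{sub:global}]\label{cor:global}
We have
\[
\prod_p\frac{\varepsilon_p(X,\G)}{\varepsilon_p(X,1)^r}=\zeta\cdot\det\G(-c_X),
\]
where $\zeta$ is a root of unity. A prime $p$ can divide the order of $\zeta$ only if it divides the order of $\det\G$ and the fiber at $p$ has non-isolated singularities.
\end{corollary}

For the ring of integers of a number field, $-c_X$ is the different, and this is Hecke's formula for unramified characters.

\subsection{}
We outline the proof of Theorem \ref{mainB}. To an endomorphism of a torsion complex on $S$ we attach a trace $t$, in two ways. The first applies to the direct image $\cH_X$ of the constant sheaf on a regular model, and it is computed by Bloch's class. The second applies to every complex that becomes tame over a fixed extension $L/K$. It is additive, so it can be computed by d\'evissage of the nearby cycles, and this gives the Artin class. Both constructions regard $X\times_S\Spec\cO_L$ as a hypersurface in a regular scheme. If $F=0$ and $E=0$ are equations of the two factors, the two ambient schemes are joined by the family $(1-\lambda)F+\lambda E=0$. Its members are regular, and this forces the two traces to agree.

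The comparison of $X$ with $\Spec\cO_L$ through traces is inspired by the non-commutative arguments of To\"en--Vezzosi \cite{TV} and Beraldo--Pippi \cite{BP}. The localization in Section \ref{sec:loc} is close in spirit to the non-acyclicity class of Yang and Zhao \cite{YZ25}. That Kummer covers of an equation detect the conductor has an analogue in Arinkin's computation of the local Katz--Radon transform \cite{Ar}.

\subsection{}
Section \ref{sec:cc} recalls local constants and extends \eqref{eq:UYZ} to singular schemes. Section \ref{sec:artin} defines the Artin class and proves Theorem \ref{mainA}. Section \ref{sec:loc} contains the localization construction, and Section \ref{sec:trace} defines and compares the two traces. Theorem \ref{mainB} and Corollary \ref{cor:global} are proved in Section \ref{sec:bloch}.

\subsection*{Notation and Conventions}
\begin{enumerate}
\item $G_K\supset I\supset I^w$ are the Galois, inertia and wild inertia groups of $K$. Frobenius elements are geometric, and $\dimtot=\dim+\mathrm{Sw}$.
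\item $K(Y,\Lambda)$ is the Grothendieck group of constructible $\Lambda$-sheaves on $Y$. For a smooth sheaf $\G$ of rank $r$, we put $\G_0=[\G]-r[\Lambda]$. For a disconnected scheme, $\pab$ means the direct sum over the components.
\item For an $S$-scheme, $\iota$ and $j$ are the inclusions of the closed and the generic fiber. We write $\breve\cO$ for the completed strict henselization of $\cO_K$.
\item From Section \ref{sec:loc} on, $\Lambda_0$ is the ring of integers of a finite extension of $\mathbb Q_\ell$, and $A=\Lambda_0/\ell^m$. All functors are derived, and $\cK\tw c=\cK(c)[2c]$. For $\cK$ on $S$ we put $\cK^\vee=\RHom(\cK,A)$. Derived categories are regarded as stable $\infty$-categories; this matters only in Lemma \ref{lem:formal}(2).
\item We use Gabber's absolute purity theorem and the transitivity of Gysin maps \cite[Expos\'e XVI]{ILO}. For a closed immersion $i$ of codimension $c$ between regular schemes, purity says that the cycle class $A\to i^!A\tw c$ is an isomorphism.
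\end{enumerate}

\section{Local constants and characteristic classes}\label{sec:cc}

\subsection{}\label{sub:local}
We normalize Haar measures by $\mathrm{vol}(\cO_K)=1$. The constant $\varepsilon_0(-,\psi)$ is a homomorphism on the group of virtual representations of $G_K$, and it has the following properties \cite[4.1, 5.5.3, 6.5]{De}. If $K'/K$ is a finite unramified extension and $V$ is a virtual representation of $G_{K'}$ of dimension $0$, then
\begin{equation}\label{eq:ind}
\varepsilon_0(\Ind V,\psi)=\varepsilon_0(V,\psi\circ\Tr_{K'/K}),\qquad n(\psi\circ\Tr_{K'/K})=n(\psi).
\end{equation}
If $V$ is arbitrary and $W$ is unramified, then
\begin{equation}\label{eq:unr}
\varepsilon_0(V\otimes W,\psi)=\varepsilon_0(V,\psi)^{\dim W}\cdot\det(\Frob_k;W)^{\dimtot V+n(\psi)\dim V}.
\end{equation}

\subsection{}
Let $Y$ be a projective $k$-scheme and $\cM\in K(Y,\Lambda)$. Choose a closed immersion $i$ of $Y$ into a smooth scheme. The refined intersection of the characteristic cycle $CC(i_*\cM)$ with the zero section is a class $cc_Y\cM\in CH_0(Y)$, independent of $i$ \cite[Definition 6.7]{Sa17}. For $\Lambda=\bQl$ it is defined by reduction modulo $\ell$ \cite[Section 5]{UYZ}. It is additive, commutes with finite extensions of $k$, and is unchanged by twists by smooth sheaves of rank $1$.

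Now let $Y$ be proper. By Chow's lemma and noetherian induction, $Y$ has a finite partition into subschemes $Y_\alpha$ whose inclusions factor as $\varphi_\alpha\circ j_\alpha$, where $j_\alpha$ is an open immersion into a projective scheme. We put
\[
cc_Y\cM=\sum_\alpha\varphi_{\alpha*}\,cc\bigl(j_{\alpha!}(\cM|_{Y_\alpha})\bigr).
\]

\begin{proposition}\label{prop:finite}
Let $Y$ be a proper $k$-scheme, $\cM\in K(Y,\Lambda)$, and $\G$ a smooth sheaf of rank $r$ on $Y$. Then $R\Gamma(Y_{\bar k},\cM\otimes\G_0)$ has virtual dimension $0$, and
\begin{equation}\label{eq:finite}
\det\bigl(\Frob_k;R\Gamma(Y_{\bar k},\cM\otimes\G_0)\bigr)=\det\G(cc_Y\cM).
\end{equation}
The image of $cc_Y\cM$ in $\pab(Y)$ does not depend on the choices made.
\end{proposition}

\begin{proof}
By the projection formula, it suffices to prove the first assertion for projective $Y$. Guignard \cite[Theorem 1.6]{Gu} shows that the dimension is $0$, and that \eqref{eq:finite} holds for all $\G$ with some zero-cycle $z$, independent of $\G$, in place of $cc_Y\cM$. Characters of finite order determine the values of all characters on $z-cc_Y\cM$. So we may assume that $\G$ comes from a torsor $Y'\to Y$ under a finite group $\Gamma$.

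We claim that, over any infinite algebraic extension of $k$, the torsor extends to a smooth projective scheme containing $Y$. We use the Godeaux--Serre construction. Embed $Y'$ equivariantly in $\mathbb P(V)$, for a representation $V$ of $\Gamma$ of dimension $N+1$, and then diagonally in $\mathbb P(V^{\oplus(2N+1)})$. Let $Z$ be the quotient of the latter space by $\Gamma$, and let $B\subset Z$ be the image of the non-free locus. No element $\ne1$ of $\Gamma$ acts on $V$ as a scalar, so $B$ has codimension $>2N$. The scheme $Z-B$ is smooth, contains $Y$, and carries an extension of the torsor. Both $Y$ and its tangent spaces have dimension $\le N$. Hence, by the Bertini theorem of Kleiman and Altman \cite[Theorem 7]{KA}, the intersection of $Z$ with $\dim Z-2N$ general hypersurfaces of large degree containing $Y$ is smooth and misses $B$. This proves the claim.

Apply the claim to the $\mathbb Z_2$-extension and to the $\mathbb Z_3$-extension of $k$. By \eqref{eq:UYZ}, formula \eqref{eq:finite} holds over two finite extensions of coprime degrees. An extension of degree $d$ raises both sides to the power $d$, so \eqref{eq:finite} holds over $k$.

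For $\Lambda=\bQl$, the last assertion follows from \eqref{eq:finite}. The case $\Lambda=\bFl$ follows from this one, because the reduction map $K(Y,\bQl)\to K(Y,\bFl)$ is surjective by \cite[Theorem 33]{Se}.
\end{proof}

\section{Artin class}\label{sec:artin}

\subsection{}
Let $Y$ be a proper $k$-scheme. A sheaf on $Y\times_s\eta$ is a sheaf on $Y_{\bar s}$ with a continuous action of $G_K$ compatible with the action on $\bar s$ \cite[XIII]{SGA7}.

Let $\tau$ be an irreducible $\Lambda$-representation of $I$ with finite image. Its stabilizer in $G_K$ is the Galois group of a finite unramified extension $K_\tau$, with residue field $k_\tau$. Since $G_{K_\tau}/I\simeq\widehat{\mathbb Z}$, Schur's lemma shows that $\tau$ extends to a representation $V_\tau$ of $G_{K_\tau}$ with finite image, unique up to an unramified twist. Below, $\tau$ runs over representatives of the $G_K$-orbits, and $p_\tau\colon Y_{k_\tau}\to Y$ is the projection.

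\begin{lemma}\label{lem:clifford}
Every $\cN\in K(Y\times_s\eta,\Lambda)$ is uniquely a finite sum
\begin{equation}\label{eq:clifford}
\cN=\sum_\tau\Ind_{G_{K_\tau}}^{G_K}(\cN_\tau\boxtimes V_\tau),\qquad\cN_\tau\in K(Y_{k_\tau},\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cN$ be a constructible sheaf. The group $I$ acts by automorphisms of the underlying sheaf on $Y_{\bar s}$. Some open subgroup of $I$ acts unipotently. This is clear for $\bFl$. For $\bQl$, apply Grothendieck's monodromy theorem to the stalk at one closed point of each connected stratum. Hence $\cN$ has a finite filtration such that $I$ acts semisimply, through a finite quotient, on the graded pieces.

The sheaves with such an action form a subcategory closed under subquotients and finite sums. By d\'evissage, it has the same Grothendieck group as the whole category. By isotypic decomposition, the functors $\cN\mapsto\mathcal Hom_I(V_\tau,\cN)$ identify it with the direct sum of the categories of constructible sheaves on the $Y_{k_\tau}$. The inverse is given by the right side of \eqref{eq:clifford}.
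\end{proof}

\begin{definition}\label{def:artin}
Let $X$ be proper over $S$ and $\F\in D^b_c(X,\Lambda)$. Put $Y=X_s$, and let $\cN=[R\Psi\F]$ be the class of the nearby cycles. We set
\[
a_X\F=\sum_\tau\dimtot V_\tau\cdot p_{\tau*}\,cc(\cN_\tau)-cc_Y(\F|_Y),\qquad
b_X\F=\sum_\tau\dim V_\tau\cdot p_{\tau*}\,cc(\cN_\tau).
\]
\end{definition}

These classes do not depend on the choice of the $V_\tau$. They are well defined in $CH_0(Y)$ if $Y$ is projective, and in $\pab(Y)$ in general.

\begin{theorem}\label{thm:twist}
Formula \eqref{eq:mainA} holds for every proper $S$-scheme $X$, every $\F\in D^b_c(X,\Lambda)$ and every smooth sheaf $\G$ of rank $r$ on $X$.
\end{theorem}

\begin{proof}
As $\G$ is smooth, $R\Psi(\F\otimes\G)=R\Psi\F\otimes\G|_Y$. Proper base change and \eqref{eq:clifford} give an equality of virtual representations
\[
R\Gamma(X_{\bar\eta},\F\otimes\G_0)=\sum_\tau\Ind(W_\tau\otimes V_\tau),\qquad W_\tau=R\Gamma(Y_{\bar s},\cN_\tau\otimes\G_0).
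\]
Each $W_\tau$ is unramified. By Proposition \ref{prop:finite} over $k_\tau$, it has dimension $0$ and $\det(\Frob_{k_\tau};W_\tau)=\det\G(p_{\tau*}cc(\cN_\tau))$. So \eqref{eq:ind} and \eqref{eq:unr} yield
\[
\varepsilon_0\bigl(R\Gamma(X_{\bar\eta},\F\otimes\G_0),\psi\bigr)=\prod_\tau\det\G\bigl(p_{\tau*}cc(\cN_\tau)\bigr)^{\dimtot V_\tau+n(\psi)\dim V_\tau}.
\]
By Proposition \ref{prop:finite} again, the second factor of \eqref{eq:eps} for $\F\otimes\G_0$ equals $\det\G(-cc_Y(\F|_Y))$. The product of the two factors is the right side of \eqref{eq:mainA}.
\end{proof}

\section{Localization of cycle classes}\label{sec:loc}

\subsection{}\label{sub:nu}
Let $M$ be a noetherian $\mathbb Z[1/\ell]$-scheme, $h$ a function on $M$, and $i\colon V(h)\to M$ its zero scheme. Put $M_a=M[x]/(x^{\ell^a}-h)$, and let $\kappa\colon\varprojlim M_a\to M$ be the projection. It is integral, and it is a universal homeomorphism over $V(h)$. For $\cK\in D^+(M,A)$, put $\phi_h\cK=i^!\kappa_*\kappa^*\cK$. The canonical map $i^!\cK\to i^*\cK$ factors as
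\[
i^!\cK\to\phi_h\cK\to i^*\kappa_*\kappa^*\cK=i^*\cK.
\]
We call a closed subset $Z\subset V(h)$ \emph{admissible} if it contains the support of $\phi_h\cK$. In that case the second arrow lifts uniquely to the complex $\underline{R\Gamma}_Z(i^*\cK)$ of sections with support in $Z$. We obtain a lift
\begin{equation}\label{eq:nu}
\nu_h\colon i^!\cK\to\underline{R\Gamma}_Z(i^*\cK)
\end{equation}
of the canonical map. It is natural in $\cK$, and it has the following properties.
\begin{enumerate}
\item Let $u\colon M'\to M$ be a morphism, and let $Z'\supset u^{-1}(Z)$ be admissible for $(h\circ u,u^*\cK)$. Then $\nu_h$ and $\nu_{h\circ u}$ commute with the base change maps.
\item Let $u$ be proper, and let $u^{-1}(Z)$ be admissible for $(h\circ u,\cK')$. Then $Z$ is admissible for $(h,u_*\cK')$, and $\nu_h=u_*\nu_{h\circ u}$.
\item Suppose that, near a point $x$, the scheme $M$ is smooth over some base, $V(h)$ is a smooth relative divisor, and $\cK$ is smooth. Then $\phi_h\cK=0$ near $x$.
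\end{enumerate}
Property (1) follows from the uniqueness of the lift, and (2) from proper base change. In (3), $V(h)$ is a smooth divisor in each of the smooth schemes $M_a$. So $\phi_h\cK$ is a colimit of copies of $i^*\cK\tw{-1}$ in which the transition maps are multiplication by $\ell$, and this colimit is zero.

For a section $v$ of a vector bundle $\cE$ of rank $c$ on a scheme $U$, let $e(\cE,v)\in H^{2c}_{V(v)}(U,A(c))$ be the pull-back by $v$ of the cycle class of the zero section.

\begin{lemma}\label{lem:euler}
Let $\gamma\colon U\to M$ be a closed immersion of codimension $c\geq1$ between smooth schemes over a base $B$, with conormal bundle $\cE$. Let $h$ be a function on $M$ vanishing on $U$, with image $dh\in\Gamma(U,\cE)$. Let $Z\subset V(h)$ be a closed subset containing all points of $V(h)$ at which the differential of $h$ relative to $B$ vanishes. Then
\[
\gamma^*\nu_h(\cl(\gamma))=(-1)^c\,e(\cE,dh)\qquad\text{in }H^{2c}_{Z\cap U}(U,A(c)).
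\]
\end{lemma}

\begin{proof}
The set $Z$ is admissible for $A$ by \ref{sub:nu}(3). We may take it minimal, so that $Z\cap U=V(dh)$. Call the left side $e'(M,h)$. By \ref{sub:nu}(1), it commutes with every base change of $B$.

Let $\widetilde M\to B\times\A^1$ be the deformation of $M$ to the normal bundle $N$ of $U$, with parameter $\lambda$. The function $h/\lambda$ on $\widetilde M$ vanishes on $U\times\A^1$, and its image in the conormal bundle is $dh$. The class $e'(\widetilde M,h/\lambda)$ has supports in $V(dh)\times\A^1$, so it is constant in $\lambda$. Thus $e'(M,h)=e'(N,dh)$, where $dh$ is viewed as a linear function on $N$.

We now regard $(N,dh)$ over the base $U$. This enlarges $Z$ without changing $Z\cap U$. Let $\mathbb V$ be the total space of $\cE$. Then $(N,dh)$ is the base change by $dh\colon U\to\mathbb V$ of $N\times_U\mathbb V$ with its tautological function. The class $e'$ of the latter lies in $H^{2c}_U(\mathbb V,A(c))$, which is free over $H^0(U,A)$ on the class of the zero section. Hence $e'(N,dh)=\mu\cdot e(\cE,dh)$, where $\mu\in H^0(U,A)$ depends only on $\cE$ and commutes with base change. Since $\cE$ is locally trivial, $\mu$ is a constant depending only on $c$.

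To find $\mu$, forget the supports. The class $e'$ becomes the self-intersection $c_c(\cE^\vee)$, and $e$ becomes $c_c(\cE)$. The example $\cE=\cO(1)^{\oplus c}$ on $\mathbb P^c$ gives $\mu=(-1)^c$.
\end{proof}

\section{Traces over a trait}\label{sec:trace}

\subsection{}
Throughout this section we fix a totally ramified separable extension $L/K$ of $p$-power degree. Let $E(y)$ be the Eisenstein polynomial of a uniformizer of $L$. Then $\pi=E(0)$ is a uniformizer of $K$.

A regular model need not be a hypersurface in a smooth $S$-scheme. The next lemma is a substitute.

\begin{lemma}\label{lem:chart}
Let $X$ be a regular model. There exist a smooth morphism $\alpha\colon P\to S$, a non-zero-divisor $F\in\Gamma(P,\cO_P)$, a smooth $S$-morphism $\rho\colon U=V(F)\to X$, and a $k$-morphism $\theta\colon T\to U_s$, with the following properties.
\begin{enumerate}
\item The $X_s$-scheme $T$ is the perfection of a torsor under a vector bundle.
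\item For every $x\in T(\bar k)$, the point $\theta(x)$ lifts to a point $\tilde x\in P(\breve\cO)$ with $F(\tilde x)=\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Jouanolou--Thomason lemma \cite[Proposition 4.4]{We}, there is an affine scheme $X'$ which is a torsor under a vector bundle on $X$. Embed $X'$ in $\A^N_S$, with ideal $J$, and let
\[
P'=\Spec\cO_K[x_1,\dots,x_N][F,J/F]
\]
be the deformation to the normal bundle, with parameter $F$. The divisor $V(F)$ is the normal bundle of $X'$. It is smooth over $X$, hence regular, and so $P'$ is regular along it. Let $P$ be the smooth locus of $P'\to S$.

Let $T=\Spec R$ be the perfection of $X'_s$. Put $\widetilde R=W(R)\otimes_{W(k)}\cO_K$ in mixed characteristic, and $\widetilde R=R[[\pi]]$ in equal characteristic. Then $\widetilde R$ is flat over $\cO_K$, and $\widetilde R/\pi=R$. Lift the coordinates $x_i$ to $\widetilde R$. The ideal $J$ then maps into $\pi\widetilde R$, so setting $F=\pi$ defines a morphism $\Spec\widetilde R\to P'$. Let $\theta$ be its reduction modulo $\pi$.

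A point $x\in T(\bar k)$ induces $\widetilde R\to\breve\cO$, hence a point $\tilde x\in P'(\breve\cO)$ with $F(\tilde x)=\pi$. A regular scheme of finite type over a trait is smooth along every section. So $\theta$ factors through $P$.
\end{proof}

By (1), pull-back from $X_s$ to $T$ is fully faithful on derived categories, and it remains so after base change.

\subsection{}\label{sub:nuX}
Let $f\colon X\to S$ be a regular model of relative dimension $n$, and fix data as in Lemma \ref{lem:chart}. Put $\cH_X=f_*A$. By purity, the fundamental class $A\tw n\to f^!A$ is an isomorphism. So $\cH_X^\vee=\cH_X\tw n$, and the evaluation $\cH_X^\vee\otimes\cH_X\to A$ is the cup product followed by $\Tr_f$.

Let $\cK\in D_{\rm ctf}(S,A)$, and let $i\colon U\to P$ be the inclusion. As $\alpha$ and $\rho$ are smooth, we have
\[
i^!\alpha^*\cK=\rho^*f^!\cK\tw{-n-1},\qquad\iota^!i^*\alpha^*\cK=\rho^*\iota^!f^*\cK.
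\]
The set $U_s$ is admissible for $(F,\alpha^*\cK)$ by \ref{sub:nu}(3). By full faithfulness, $\theta^*\nu_F$ is the pull-back of a unique morphism $\iota^*f^!\cK\to\iota^!f^*\cK\tw{n+1}$ on $X_s$. Its direct image on $s$ is a morphism
\begin{equation}\label{eq:nuX}
\nu_X\colon\iota^*\RHom(\cH_X,\cK)\to\iota^!(\cH_X^\vee\otimes\cK)\tw1,
\end{equation}
natural in $\cK$. Take $\cK=\cH_X$, compose with the evaluation, and use $\iota^!A\tw1=A$. Since $S$ is henselian, we obtain maps
\[
t_X\colon\Ext^q_S(\cH_X,\cH_X)\to H^q(k,A),\qquad q=0,1.
\]

For $\xi\in H^q(X,A)$, we also write $\xi$ for the cup product with $\xi$. For a zero-cycle $z=\sum n_x[x]$, we put $\xi(z)=\sum n_x\,\mathrm{cor}_{k(x)/k}(\xi|_x)$. We identify $H^1(k,A)$ with $A$ by evaluation at $\Frob_k$. For $q=1$, $\xi(z)$ is then the value of the character $\xi$ at the image of $z$ in $\pab(X)$.

\begin{proposition}\label{prop:lef}
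\begin{enumerate}
\item For $\xi\in H^q(X,A)$, we have $t_X(\xi)=\xi((\Delta_X,\Delta_X)_S)$.
\item Let $K'/K$ be a finite Galois extension with Artin character $\mathrm{ar}$, and let $X=\Spec\cO_{K'}$. Then $t_X(\sigma)=-\mathrm{ar}(\sigma)$ for every $\sigma\in\mathrm{Gal}(K'/K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $M=P\times_SX$, which is smooth over $X$. Repeat the construction of \ref{sub:nuX} with the constant sheaf on $M$, the function $F$, and the scheme $T\times_kX_s$. This gives a morphism
\[
\nu'\colon\iota^*\pr_2^!A\to\iota^!A\tw{n+1}
\]
on $(X\times_SX)_s$. By \ref{sub:nu}(2) for $M\to P$, its direct image on $s$ is $\nu_X$ for $\cK=\cH_X$.

Under the identification $\Ext^q_S(\cH_X,\cH_X)=H^q(X\times_SX,\pr_2^!A)$, the element $\xi$ corresponds to $\pr_2^*\xi\cup[\Delta]$, where $[\Delta]$ is the class of the diagonal. The evaluation corresponds to $\Tr_f\circ\Delta^*$. Hence
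\begin{equation}\label{eq:lef}
t_X(\xi)=\Tr_f(\xi\cup\omega),\qquad\omega=\Delta^*\nu'[\Delta]\in H^{2n+2}_{X_s}(X,A(n+1)).
\end{equation}
We regard classes with supports in the closed fiber as morphisms $A\to\iota^!A\tw{n+1}$. Such a morphism on $X_s$ is determined by its pull-back to $T$.

Let $\gamma\colon U\to M$ be the graph of $\rho$. It is a closed immersion of smooth $X$-schemes of codimension $n+1$, and $[\Delta]$ pulls back to $\cl(\gamma)$. So $\theta^*\rho^*\omega=\theta^*\gamma^*\nu_F(\cl(\gamma))$. By Lemma \ref{lem:euler}, this is $(-1)^{n+1}\theta^*e(\cE,dF)$, where $\cE$ is the conormal bundle of $\gamma$.

The conormal sequence of $U\to U\times_SX\to M$ reads
\[
0\to\cO_U\xrightarrow{dF}\cE\to\rho^*\Omega^1_{X/S}\to0.
\]
It follows that $\rho^*(c^X_{n+1,X_s}(\Omega^1_{X/S})\cap[X])$ is the localized top Chern class of $(\cE,dF)$ in the sense of \cite[14.1]{Fu}. Indeed, if $D$ is the exceptional divisor of the blow-up of $V(dF)$, both classes are the direct image of $c_n(\cE/\cO(D))\cap[D]$; cf.\ \cite[Section 2.3]{KS04}. The cycle class of this localized top Chern class is $e(\cE,dF)$. Therefore $\omega$ is the cycle class of $(\Delta_X,\Delta_X)_S$, and \eqref{eq:lef} gives (1).

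(2) For $\sigma=1$ this follows from (1), since $\mathrm{ar}(1)$ is the length of $\Omega^1_{X/S}$ over $\cO_K$. For $\sigma\ne1$, we repeat the argument with the graph of $\sigma$ in place of $[\Delta]$. That graph pulls back to a divisor $\gamma_\sigma$ on $M$, and we must compute $\gamma^*\nu_F(\cl(\gamma_\sigma))$.

Since $\nu_F$ lifts the canonical map $i^!\to i^*$, the classes $\nu_F(\cl(\gamma_\sigma))$ and $\cl(\gamma_\sigma)$ agree in the cohomology of $V(F)\subset M$ with supports in $V(F)_s\cup\gamma_\sigma$. The inverse image of this set under $\gamma$ is $U_s$. Hence $\gamma^*\nu_F(\cl(\gamma_\sigma))$ is the class of the divisor $\gamma^{-1}(\gamma_\sigma)=\rho^{-1}(X^\sigma)$, where $X^\sigma$ is the fixed subscheme. So $t_X(\sigma)$ is the length of $X^\sigma$ over $\cO_K$, which is $-\mathrm{ar}(\sigma)$ by definition.
\end{proof}

\subsection{}
We turn to the second trace. Let $\beta\colon Q\to S$ be the henselization of $\Spec\cO_K[y]$ at $(\pi,y)$. Put $S'=\Spec\cO_L=V(E)$, with inclusion $i_L\colon S'\to Q$ and projection $g\colon S'\to S$. We say that $\cT\in D^b_c(Q,A)$ is \emph{tame} if its cohomology sheaves are smooth on $V(y)$, and are smooth on $Q-V(y)$ with tame ramification along $V(y)$. We write $\cT$ also for its pull-back to any $Q$-scheme.

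\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item The functor $i_L^*$ is an equivalence from the tame complexes on $Q$ to the objects of $D^b_c(S',A)$ with tamely ramified generic fiber.
\item Let $N$ be a regular $Q$-scheme, $i\colon V(u)\to N$ a divisor, and $x\in V(u)$ a point above the closed point of $Q$. Suppose that $y,u$ are part of a regular system of parameters at $x$. Then, for tame $\cT$, the Gysin map $i^*\cT\to i^!\cT\tw1$ is an isomorphism at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Abhyankar's lemma, the tame fundamental group of $Q-V(y)$ is the tame Galois group of $L$. The fundamental group of $V(y)$ is $G_k$. By purity for the Kummer covers, these two groups compute the cohomology of the sheaves in question on the two strata, and the gluing functor is the cohomology of the tame inertia group. The same description holds on $S'$, and $i_L^*$ respects it.

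(2) We may pass to strict henselizations. Let $\mathbb F$ be the residue field of $A$. The tame complexes are then generated, under shifts, cones and direct summands, by $\mathbb F_{V(y)}$ and the direct images of $\mathbb F$ from the covers $Q[y^{1/d}]$ with $d$ prime to $p\ell$. By hypothesis, the base changes of $N$ and $V(u)$ to $V(y)$ and to $Q[y^{1/d}]$ are regular pairs of codimension $1$ at $x$. So absolute purity applies to each generator.
\end{proof}

\subsection{}\label{sub:nuL}
Let $\cK\in D_{\rm ctf}(S,A)$, let $\cT$ be tame of finite Tor-dimension, and put $\cT'=i_L^*\cT$. The complex $\cT$ is locally acyclic over $S$ \cite[XIII, 2.1.11]{SGA7}. Hence the canonical map
\begin{equation}\label{eq:ula}
\beta^*\cK^\vee\otimes\cT\to\mathcal C:=\RHom(\beta^*\cK,\cT)
\end{equation}
is an isomorphism \cite[Theorem 2.16]{LZ}. By this and Lemma \ref{lem:tame}(2),
\[
i_L^*\mathcal C=g^*\cK^\vee\otimes\cT',\qquad i_L^!\mathcal C=\RHom(g^*\cK,\cT')\tw{-1}.
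\]
The closed point of $S'$ is admissible for $(-E,\mathcal C)$ by \ref{sub:nu}(3). The direct image of $\nu_{-E}$ gives a morphism
\begin{equation}\label{eq:nuL}
\nu_L\colon\iota^*\RHom(\cK,g_*\cT')\to\iota^!(\cK^\vee\otimes g_*\cT')\tw1,
\end{equation}
natural in $\cK$ and in $\cT$. The following comparison is the central step.

\begin{proposition}\label{prop:compare}
For every regular model $X$, the two morphisms
\[
\nu_X,\ \nu_L\colon\iota^*\RHom(\cH_X,g_*\cT')\to\iota^!(\cH_X^\vee\otimes g_*\cT')\tw1
\]
are equal.
\end{proposition}

\begin{proof}
Put $N=P\times_SQ$, and let $v\colon H\to N$ be the inclusion of $H=V(F,E)=U\times_SS'$. Up to nilpotents, $H_s=U_s$. Consider
\[
M=V\bigl((1-\lambda)F+\lambda E\bigr)\subset N\times\A^1_\lambda,\qquad h=F-E.
\]
On $M$ we have $F=\lambda h$ and $E=(\lambda-1)h$. So $V(h)=H\times\A^1$; let $i$ be its inclusion in $M$. The fibers of $(M,h)$ at $\lambda=1$ and $\lambda=0$ are
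\[
(M_1,h)=(P\times_SS',F),\qquad(M_0,h)=(U\times_SQ,-E).
\]
Along $H_\eta$, the differentials $dF$ and $dE$ are independent and $\cT$ is smooth. Hence $H_s\times\A^1$ is admissible for $(h,\cT)$, and $H_s$ is admissible on $M_0$ and on $M_1$.

Let $x\in T(\bar k)$ and $\lambda\in\bar k$. Take $\tilde x$ as in Lemma \ref{lem:chart}(2), and a lift $\tilde\lambda\in\breve\cO$ of $\lambda$. At the $\breve\cO$-point $(\tilde x,\,y=0,\,\tilde\lambda)$ of $N\times\A^1$, the equation of $M$ takes the value
\[
(1-\tilde\lambda)\pi+\tilde\lambda\pi=\pi.
\]
So the restriction of this equation to $V(y)$ is not in the square of the maximal ideal at $(\theta(x),0,\lambda)$. Thus $y$ and the equation of $M$ are part of a regular system of parameters, at every point of the image of $T\times\A^1$. The same holds for $M_0$ and $M_1$ in $N$. By Lemma \ref{lem:tame}(2), the Gysin map of $M\subset N\times\A^1$ induces a morphism
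\begin{equation}\label{eq:gysin}
i^!(\cT|_M)\to(v\times\id)^!\cT\tw1=\pr_H^*v^!\cT\tw1
\end{equation}
which becomes an isomorphism on $T\times\A^1$. Divisor classes commute with pull-back, so \eqref{eq:gysin} is compatible with the analogous isomorphisms for $M_0$ and $M_1$.

Therefore $\nu_h$ defines a morphism on $T\times\A^1$ between the pull-backs of the two complexes $\theta^*\iota^*v^!\cT\tw1$ and $\theta^*\iota^!v^*\cT$ on $T$. Pull-back along $T\times\A^1\to T$ is fully faithful, so this morphism has the same restriction at $\lambda=0$ and at $\lambda=1$. By \ref{sub:nu}(1), these restrictions are the morphisms defined by $(M_0,-E)$ and by $(M_1,F)$.

Let $f'$ and $f_Q$ be the base changes of $f$ to $S'$ and to $Q$. Since $N\to Q$ and $\rho$ are smooth, we have $v^!\cT\tw1=\rho^*f'^!i_L^!\cT\tw{-n}$. So the common restriction descends to a morphism
\begin{equation}\label{eq:common}
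\iota^*f'^!i_L^!\cT\to\iota^!f'^*\cT'\tw n
\end{equation}
on $X_s$. We compute its direct image on $s$ from each end of the family.

At $\lambda=1$, the map \eqref{eq:gysin} is induced by $\cT'\simeq i_L^!\cT\tw1$. Apply \ref{sub:nu}(2) to the finite morphism $M_1\to P$. It shows that the direct image of \eqref{eq:common}, twisted by $\tw1$, is $\nu_X$ for $\cK=g_*\cT'$.

At $\lambda=0$, the map \eqref{eq:gysin} is induced by the map $f_Q^*\cT\tw n\to f_Q^!\cT$ given by the fundamental class of $f$. The direct image of this map on $Q$ is \eqref{eq:ula} for $\cK=\cH_X$. Apply \ref{sub:nu}(1) to the smooth morphism $M_0\to X\times_SQ$, and \ref{sub:nu}(2) to $f_Q$. They show that the direct image of \eqref{eq:common}, twisted by $\tw1$, is $\nu_L$.
\end{proof}

\subsection{}\label{sub:t}
Let $\mathcal D_L\subset D_{\rm ctf}(S,A)$ be the stable subcategory of complexes whose generic fiber becomes tame over $L$. For $\cK'\in\mathcal D_L$, the complex $g^*\cK'$ extends functorially to a tame complex on $Q$, by Lemma \ref{lem:tame}(1). Since $p$ is invertible in $A$, the unit $\cK'\to g_*g^*\cK'$ has the natural retraction $[L:K]^{-1}\Tr_g$. Composing the unit, $\nu_L$, and the retraction, we get a transformation of exact bifunctors on $\mathcal D_L$:
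\[
\nu\colon\iota^*\RHom(\cK,\cK')\to\iota^!(\cK^\vee\otimes\cK')\tw1.
\]
For $\cK'=\cK$, composition with the evaluation gives $t\colon\iota^*\RHom(\cK,\cK)\to A$. We write $t(u;\cK)\in H^q(k,A)$ for its value on $u\in\Ext^q_S(\cK,\cK)$.

Proposition \ref{prop:compare} and the naturality of $\nu_X$ show that $\nu=\nu_X$ when the first argument is $\cH_X$. Thus
\begin{equation}\label{eq:tt}
t(u;\cH_X)=t_X(u)\qquad\text{whenever }\cH_X\in\mathcal D_L.
\end{equation}
The construction commutes with the reduction $\Lambda_0/\ell^{m+1}\to\Lambda_0/\ell^m$. It also commutes with unramified extensions of $K$, over which we keep the same polynomial $E$.

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item For morphisms $u\colon\cK\to\cK'$ and $v\colon\cK'\to\cK$ in $\mathcal D_L$, we have $t(vu;\cK)=t(uv;\cK')$.
\item For an endomorphism $(u',u,u'')$ of degree $q$ of a cofiber sequence $\cK'\to\cK\to\cK''$, we have $t(u;\cK)=t(u';\cK')+t(u'';\cK'')$.
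\item Let $W\in D_{\rm ctf}(s,A)$, viewed as a smooth complex on $S$, and let $w\in\Ext^q(W,W)$. Then $t(w\otimes\id;W\otimes\cK)=\Tr(w)\cdot t(\id;\cK)$.
\item Let $e\colon S_1\to S$ be a connected finite \'etale cover, and let $u$ be an endomorphism of degree $q$ of a complex $\cK_1$ on $S_1$ with $e_*\cK_1\in\mathcal D_L$. Then $t(e_*u;e_*\cK_1)=\mathrm{cor}\,t(u;\cK_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from the naturality of $\nu$ and of the evaluation. For fixed $u$, the identity even holds as an equality of morphisms $\iota^*\RHom(\cK',\cK)\to A$.

(2) For an exact bifunctor $B$, let $\Sigma B$ be the fiber of $B(\cK,\cK)\to B(\cK',\cK'')$. It maps naturally to $B(\cK',\cK')$, $B(\cK,\cK)$ and $B(\cK'',\cK'')$. An endomorphism of the cofiber sequence is a class in $\Sigma\RHom$. The transformation $\nu$ carries it to a class in $\iota^!\Sigma((-)^\vee\otimes-)\tw1$, compatibly with the three maps.

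Now $\Sigma((-)^\vee\otimes-)$ is the step $\mathrm{Fil}^0$ of the filtered complex $\cK^\vee\otimes\cK$. The evaluation is a filtered map to $A$ with its trivial filtration. On $\mathrm{Fil}^0$ it therefore factors through $\mathrm{gr}^0=(\cK'^\vee\otimes\cK')\oplus(\cK''^\vee\otimes\cK'')$, where it is the sum of the two evaluations; cf.\ \cite[(TC4), (TC5)]{May}.

(3) Every functor used to define $\nu$ commutes with tensor products by smooth complexes of finite Tor-dimension. So the morphism $t$ for $W\otimes\cK$ is the tensor product of $\Tr\colon W^\vee\otimes W\to A$ with the morphism $t$ for $\cK$.

(4) The two sides come from two morphisms $e_*\iota^*\RHom(\cK_1,\cK_1)\to A$. Since $e_*$ is left adjoint to $e^*$, it suffices to compare their adjoints. These are equal by the proof of (1), applied to the direct summand $\cK_1$ of $e^*e_*\cK_1$.
\end{proof}

\begin{proposition}\label{prop:values}
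\begin{enumerate}
\item We have $t(\id;\iota_*A)=1$.
\item Let $V$ be an absolutely irreducible representation of $G_K$ over $\Lambda_0[1/\ell]$ which has finite image and becomes tame over $L$. For a stable lattice $V^\circ$, we have $t(\id;j_!(V^\circ\otimes A))=-\dimtot V$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $X$ be the blow-up of $\mathbb P^1_S$ at a rational point of the closed fiber. Its only non-smooth point has equation $uv=\pi$, so its Bloch class has degree $1$. The Bloch class of $\mathbb P^1_S$ is $0$. The cofiber of $\cH_{\mathbb P^1}\to\cH_X$ is $\iota_*A\tw{-1}$. Now apply Proposition \ref{prop:lef}(1), \eqref{eq:tt}, and Lemma \ref{lem:formal}(2) and (3).

(2) Let $\Gamma=\mathrm{Gal}(K'/K)$ be the image of $G_K$, let $\Gamma_0$ be its inertia subgroup, and put $X=\Spec\cO_{K'}$. Then $\cH_X$ lies in $\mathcal D_L$, and its stalks are $A[\Gamma]$ and $A[\Gamma/\Gamma_0]$. By Proposition \ref{prop:lef}(2), \eqref{eq:tt}, Lemma \ref{lem:formal} and (1), we have
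\begin{equation}\label{eq:swan}
t(\sigma;j_!A[\Gamma])=-\mathrm{ar}(\sigma)-\mathrm{reg}_{\Gamma/\Gamma_0}(\sigma)=-(\mathrm{sw}+\mathrm{reg}_\Gamma)(\sigma),
\end{equation}
where $\mathrm{sw}$ is the Swan character and $\mathrm{reg}$ denotes a regular character.

Choose equivariant maps $u\colon V^\circ\to\Lambda_0[\Gamma]$ and $v\colon\Lambda_0[\Gamma]\to V^\circ$ with $vu=c\cdot\id$ and $c\neq0$. Then $c^{-1}uv$ is a primitive idempotent of the group algebra belonging to $V$. The self-dual character $\mathrm{sw}+\mathrm{reg}_\Gamma$ takes the value $\dimtot V$ on it. Lemma \ref{lem:formal}(1) and \eqref{eq:swan} give
\[
c\cdot t(\id;j_!(V^\circ\otimes A))=-c\cdot\dimtot V\qquad\text{in }A.
\]
As $m$ varies, the traces on the left form an element of the domain $\Lambda_0$. So we may cancel $c$.
\end{proof}

\section{Bloch class}\label{sec:bloch}

\subsection{}
To compute $t$ on a cup product, we need an infinitesimal form of the twist formula over a finite field.

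\begin{lemma}\label{lem:inf}
Let $Y$ be a proper $k$-scheme, $\cM\in D^b_c(Y,\Lambda_0)$ and $\xi\in H^1(Y,\mathbb Z/\ell^m)$. Then
\[
\Tr\bigl(\xi;R\Gamma(Y_{\bar k},\cM\otimes A)\bigr)=\xi\bigl(cc_Y(\cM\otimes\bQl)\bigr)\qquad\text{in }H^1(k,A)=A.
\]
\end{lemma}

\begin{proof}
Put $C=\mathbb Z/\ell^m$ and $z=cc_Y(\cM\otimes\bQl)$. Let $\mathcal L$ be the smooth sheaf of rank $1$ over $\Lambda_0[C]$ defined by $\xi$. The complex $R\Gamma(Y_{\bar k},\cM\otimes\mathcal L)$ is perfect over $\Lambda_0[C]$, and we have
\begin{equation}\label{eq:group}
\det\bigl(\Frob_k;R\Gamma(Y_{\bar k},\cM\otimes\mathcal L)\bigr)=[\xi(z)]\cdot\det\bigl(\Frob_k;R\Gamma(Y_{\bar k},\cM)\bigr)
\end{equation}
in $\Lambda_0[C]$. Indeed, by Proposition \ref{prop:finite} the two sides agree under every character of $C$.

Extend scalars by $\Lambda_0[C]\to A[\epsilon]/(\epsilon^2)$, $[c]\mapsto1+c\epsilon$. We obtain a first order deformation of the Galois complex $W=R\Gamma(Y_{\bar k},\cM\otimes A)$, whose class in $\Ext^1(W,W)$ is the cup product with $\xi$. The class of the induced deformation of $\det W$ is the trace of that class. This is the identity $\det(1+\epsilon B)=1+\epsilon\Tr B$, applied to Frobenius on each term of a bounded complex of finite free modules. Comparison with \eqref{eq:group} proves the lemma.
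\end{proof}

\begin{proposition}\label{prop:ell}
Let $X$ be a regular model and $\xi\in H^1(X,\mathbb Z/\ell^m)$. Then $\xi(a_X\bQl)=-\xi((\Delta_X,\Delta_X)_S)$.
\end{proposition}

\begin{proof}
Put $Y=X_s$. We first lift \eqref{eq:clifford} to integral coefficients. A torsion constructible $\Lambda_0$-sheaf on $Y\times_s\eta$ has class $0$ in the Grothendieck group. Indeed, by d\'evissage we may assume that it is the extension by zero of a smooth sheaf given by a representation of a finite group over the residue field of $\Lambda_0$. By \cite[Theorem 33]{Se}, such a representation is a virtual sum of reductions of lattices. The reduction of a lattice has class $0$, since it is the cokernel of an injective endomorphism.

It follows that inverting $\ell$ does not change the Grothendieck group. So for large $\Lambda_0$ we have
\begin{equation}\label{eq:integral}
[R\Psi\Lambda_0]=\sum_\tau\Ind(\cN^\circ_\tau\boxtimes V^\circ_\tau),
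\end{equation}
where $V^\circ_\tau$ is a lattice in $V_\tau$, and $\cN_\tau^\circ\in K(Y_{k_\tau},\Lambda_0)$ lifts $\cN_\tau$.

The relation \eqref{eq:integral} follows from finitely many exact sequences. Choose an open subgroup $I'\subset I^w$, normal in $G_K$, which acts trivially on all the sheaves in these sequences and on the $V_\tau$ that occur. The group $G_K/I^w$ has $p$-cohomological dimension $1$, so $I^w$ has a closed complement $G'$ in $G_K$. Let $L$ be the fixed field of $I'G'$. It is totally ramified of degree $[I^w:I']$, and its wild inertia group is $I'$. We apply Section \ref{sec:trace} with this $L$.

For a constructible $\Lambda_0$-complex $\cN$ on $Y\times_s\eta$ such that $I'$ acts trivially on its cohomology sheaves, put
\[
\Theta(\cN)=t\bigl(\xi;j_!R\Gamma(Y_{\bar s},\cN\otimes A)\bigr).
\]
The cup product with $\xi$ is a transformation of exact functors. So $\Theta$ is additive by Lemma \ref{lem:formal}(2). By Lemma \ref{lem:formal}(3) and (4), Proposition \ref{prop:values}(2) over $K_\tau$, and Lemma \ref{lem:inf} over $k_\tau$, we have
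\[
\Theta\bigl(\Ind(\cN_\tau^\circ\boxtimes V_\tau^\circ)\bigr)=-\dimtot V_\tau\cdot\xi\bigl(p_{\tau*}cc(\cN_\tau)\bigr).
\]
In the same way, Proposition \ref{prop:values}(1) gives $t(\xi;\iota_*\iota^*\cH_X)=\xi(cc_Y\bQl)$. The natural cofiber sequence $j_!j^*\cH_X\to\cH_X\to\iota_*\iota^*\cH_X$ and \eqref{eq:integral} now yield
\[
t(\xi;\cH_X)=\Theta(R\Psi\Lambda_0)+\xi(cc_Y\bQl)=-\xi(a_X\bQl).
\]
By \eqref{eq:tt} and Proposition \ref{prop:lef}(1), the left side is $\xi((\Delta_X,\Delta_X)_S)$. Since $\mathbb Z/\ell^m\to A$ is injective, the proposition follows.
\end{proof}

\begin{theorem}\label{thm:bloch}
Let $X$ be a regular model. The element $\delta=a_X\bQl+(\Delta_X,\Delta_X)_S$ of $\pab(X)$ has $p$-power order. It is zero if $X\to S$ is smooth outside finitely many points.
\end{theorem}

\begin{proof}
We first show that $\delta$ does not depend on $\ell\ne p$. Choose isomorphisms $\bQl\simeq\mathbb C$, a complex character $\psi$ with $n(\psi)=0$, and a complex character $\chi$ of $\pab(X)$ of finite order. The sheaves attached to $\chi$ form a compatible system, and compatible systems over a local field are stable under direct images \cite[Section 1]{Zh}. So the character of the Weil group on $R\Gamma(X_{\bar\eta},\chi)$ is independent of $\ell$. The same holds for $R\Gamma(X_{\bar s},\chi)$, by the Grothendieck trace formula. Hence $\varepsilon(X,\chi,\psi)$ is independent of $\ell$. By Theorem \ref{thm:twist}, so is $\chi(a_X\bQl)$. As $\chi$ is arbitrary, $\delta$ is independent of $\ell$.

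By Proposition \ref{prop:ell}, the pro-$\ell$ component of $\delta$ therefore vanishes for every $\ell\neq p$. Taking characters that come from $G_k$, we see that $\delta$ is represented by a zero-cycle of degree $0$. The proper $k$-scheme $X_s$ is connected, so this cycle is supported on a connected closed subscheme of dimension $\le1$. On such a scheme, the classes of degree $0$ form a finite group. Thus $\delta$ is torsion, and its order is a power of $p$.

Suppose finally that the non-smooth locus is finite. We have $[R\Psi\bQl]=[\bQl]+[R\Phi\bQl]$, and the vanishing cycles are supported on that locus. So Definition \ref{def:artin} gives
\[
a_X\bQl=\sum_x\dimtot(R\Phi\bQl)_{\bar x}\cdot[x].
\]
On the other hand, $(\Delta_X,\Delta_X)_S=(-1)^{n+1}\sum_x\mu_x[x]$, where $\mu_x$ is the Milnor number. The Deligne--Milnor formula, proved by Beraldo and Pippi \cite{BP}, states that $\dimtot(R\Phi\bQl)_{\bar x}=(-1)^n\mu_x$. Hence $\delta=0$.
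\end{proof}

\subsection{}\label{sub:global}
Theorems \ref{thm:twist} and \ref{thm:bloch} give \eqref{eq:mainB} with $\zeta=\det\G(\delta)$. This proves Theorem \ref{mainB}. For Corollary \ref{cor:global}, apply \eqref{eq:mainB} to the connected components of $X_{\mathbb Z_p}$, which are regular models, and multiply over all $p$. The primes of good reduction contribute $1$ to both sides.

\end{document}
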